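\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\def\C{\mathbb C}
\def\Gr{\operatorname{Gr}}
\def\U{\mathcal U}
\def\eps{\varepsilon}

\begin{document}
\title{The Levi problem for submanifolds of $\C^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded smooth complex surface in $\C^3$ which is locally
Stein but not Stein. It follows that the Levi problem for locally closed
$d$-dimensional submanifolds of $\C^N$ has a negative answer exactly when
$2\le d<N$. We also give a condition on the limits of tangent spaces under
which the answer is positive. The surface violates it at one point only,
where these limits fill a projective line.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y$ be a complex submanifold of dimension $d\ge1$ in $\C^N$. Our
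submanifolds are locally closed but need not be closed, and we set
$\partial Y=\overline Y\setminus Y$. We call $Y$ {\it locally Stein} if
every point of $\C^N$ has a neighborhood $U$ such that $Y\cap U$ is Stein.
(A Stein manifold may be empty or have countably many components.) This
definition raises three questions:
\begin{enumerate}
\item For which $d$ and $N$ is every locally Stein submanifold Stein?
\item Does it help if $Y$ is an increasing union of Stein domains?
\item What has to happen at $\partial Y$ when a locally Stein submanifold
is not Stein?
\end{enumerate}

To our knowledge, the first question goes back to P.~Griffiths. Its extreme
cases are classical. When $d=1$ every $Y$ is Stein by the theorem of Behnke
and Stein, and when $d=N$ a positive answer was given by Oka \cite{O}. By
Andreotti and Narasimhan \cite{AN} the answer is also positive when $Y$ is
open in a closed analytic subset of $\C^N$ which has isolated singularities
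or has dimension two. Forn\ae ss \cite{F2} found a non-Stein surface which
is a locally Stein branched domain over $\C^2$. But his surface does not
embed into any $\C^N$, because holomorphic functions do not separate its
points (see \cite{KO}).

In higher dimensions negative answers follow from recent work. Preda
\cite{Pr} realized the threefold of C\oe ur\'e and Loeb \cite{CL}, a
non-Stein bundle with Stein base and fiber, as an open subset of a Stein
space. Kusakabe and Ohsawa \cite{KO} thickened the graph of its bundle
projection to a locally Stein, non-Stein domain in a singular Stein
fourfold. After an embedding of the ambient space, the graph and the domain
give counterexamples for $d\ge3$ and sufficiently large $N$. This leaves
open the cases of surfaces and of small codimension. The construction has
no analog for surfaces, since a bundle of open Riemann surfaces over a Stein
base is always Stein (see \cite{M}).

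In this paper we answer the first two questions for all $d$ and $N$.
Theorem \ref{T:surface} provides a bounded surface in $\C^3$ which is
locally Stein, is an increasing union of Stein domains, and is not Stein.
Hence the classical cases are the only positive ones (Theorem
\ref{T:all}). As for the third question, Theorem \ref{T:gauss} shows that
at some boundary point the limits of the tangent spaces must form a set
near which there is no strictly plurisubharmonic function. The example
shows that one such point is enough, and that the set can be a single
projective line.

\section{Patching}

We will meet plurisubharmonic functions which are defined on different
pieces of a manifold and are unbounded there, but whose differences are
bounded. Such functions can be patched together by adding cut-off functions
and taking the maximum. The technique goes back to Richberg \cite{R}. We
need the form given to it by Poletsky \cite[Theorem 2.1]{P}, where the
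cut-off functions are pulled back from another manifold by a holomorphic
mapping. One of our target manifolds is compact, so we record the loss in
the Levi form instead of compensating for it. Inequalities for $dd^c$ are
understood in the sense of currents.

\begin{Lemma}\label{L:patch}
Let $P$ be a holomorphic mapping of a complex manifold $Y$ into a K\"ahler
manifold $(M,\omega)$. Let $V_j\Subset U_j$, $1\le j\le k$, be open sets in
$M$ with $P(Y)\subset\bigcup V_j$. Let $u_j$ be continuous plurisubharmonic
functions on $P^{-1}(U_j)$ such that $|u_j-u_l|\le b<\infty$ wherever both
are defined. Then there are $C>0$ and a continuous function $v$ on $Y$ such
that $dd^cv\ge-CP^*\omega$ and $v\ge u_j$ on $P^{-1}(U_j)$ for all $j$.
\end{Lemma}

\begin{proof}
Take $\chi_j\in C^\infty_0(U_j)$ with $0\le\chi_j\le1$ and $\chi_j=1$ on
$V_j$, and take $C>0$ with $b\,dd^c\chi_j\ge-C\omega$ for all $j$. Set
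\[
v_j=u_j+b\chi_j\circ P,\qquad v(y)=\max\{v_j(y):\,P(y)\in U_j\}.
\]
Fix $y_0\in Y$ and let $J$ be the set of those $j$ for which $P(y_0)$ lies
in the support of $\chi_j$. There is $l\in J$ with $P(y_0)\in V_l$. Near
$y_0$ all $v_j$ with $j\in J$ are defined, while for $j\notin J$ we have
$v_j=u_j\le u_l+b=v_l$ wherever $v_j$ is defined. Thus $v=\max_{j\in J}v_j$
near $y_0$. So $v$ is continuous, and if $\omega=dd^ch$ near $P(y_0)$, then
$v+Ch\circ P$ is plurisubharmonic near $y_0$.
\end{proof}

To pass between plurisubharmonic functions and Stein manifolds we use the
following standard facts.
\begin{itemize}
\item[(A)] If $X$ is Stein, $f:X\to M$ is holomorphic and $U\subset M$ is a
Stein open set, then $f^{-1}(U)$ is Stein. Indeed, the graph of $f$ over
this set is closed in $X\times U$.
\item[(B)] If a Stein manifold is an unbranched Riemann domain over a
bounded subset of $\C^d$ and $\delta$ is its boundary distance, then
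$-\log\delta$ is continuous and plurisubharmonic \cite[Section 5.4]{H}.
\item[(C)] A manifold with a continuous strictly plurisubharmonic
exhaustion function is Stein \cite{N}.
\item[(D)] If $v$ is a continuous plurisubharmonic function on $X$ and all
sets $\{v<t\}$ are Stein, then $X$ is Stein. Indeed, each of these sets is
Runge in the larger ones \cite{N}, and the union of such a sequence is
Stein \cite{S}.
\end{itemize}

\section{Limits of tangent spaces}

Let $\Gr$ be the Grassmannian of $d$-dimensional linear subspaces of $\C^N$
with a fixed K\"ahler form $\omega$. Let $\gamma:Y\to\Gr$,
$\gamma(y)=T_yY$, be the Gauss mapping. For $p\in\overline Y$ we denote by
$G_p(Y)$ the set of all limits of sequences $\gamma(y_n)$, where $y_n\in Y$
and $y_n\to p$. This set is compact, and it is a point when $p\in Y$.

Elencwajg \cite{E} proved that a relatively compact locally Stein domain in
a manifold with a strictly plurisubharmonic function is Stein. In our
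situation $Y$ need not extend to a larger manifold, so there is no single
boundary distance to work with. We use one for each direction of
projection.

For $L\in\Gr$ let $\U(L,t)$ be the set of graphs of linear mappings
$L\to L^\perp$ of operator norm less than $t$. It is an open subset of
$\Gr$ biholomorphic to a convex domain. A {\it sheet over $L$ with center
$y$ and radius $\rho$} is a subset of $Y$ of the form
\[
\{y+\xi+h(\xi):\,\xi\in L,\ |\xi|<\rho\},
\]
where $h$ is a holomorphic mapping into $L^\perp$, $h(0)=0$, and
$\|dh\|<1$ at every point. Sheets are open in $Y$. The orthogonal
projection makes $Y_L=\gamma^{-1}(\U(L,1))$ an unbranched Riemann domain
over $L$. Its boundary distance $\delta_L(y)$ is the largest radius of a
sheet over $L$ with center $y$.

\begin{Lemma}\label{L:radius}
Let $Y\subset\C^N$ be bounded and locally Stein. Then there are $C>0$ and a
continuous function $v_0$ on $Y$ such that $dd^cv_0\ge-C\gamma^*\omega$ and
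every $y\in Y$ is the center of a sheet of radius $e^{-v_0(y)}$.
\end{Lemma}

\begin{proof}
By the compactness of $\overline Y$ and (A) there is $\eps>0$ such that
$Y\cap B(y_0,3\eps)$ is Stein for all $y_0\in Y$. On $Y_L$ we set
$u_L=-\log\min\{\delta_L,\eps\}$. By (A) the Riemann domain
$X=Y_L\cap B(y_0,3\eps)$ is Stein. A sheet over $L$ of radius at most
$\eps$ with center in $B(y_0,\eps)$ lies in $X$. So on $Y_L\cap
B(y_0,\eps)$ the function $u_L$ does not change when $\delta_L$ is replaced
by the boundary distance of $X$. By (B) it is continuous and
plurisubharmonic.

We claim that
\begin{equation}\label{e:compare}
|u_L(y)-u_{L'}(y)|\le\log20\quad\text{when}\quad
\gamma(y)\in\U(L,1/2)\cap\U(L',1/2).
\end{equation}
Let $\sigma(\xi)=y+\xi+h(\xi)$, $|\xi|<\rho$, be a sheet over $L$. Let
$\pi$ and $\pi^\perp$ be the orthogonal projections onto $L'$ and its
orthogonal complement, and set $S=\pi\circ d\sigma(0):L\to L'$. For
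$e\in L\setminus\{0\}$ we have $|\pi^\perp d\sigma(0)e|<\frac12|Se|$, and
therefore
\[
|e|\le|d\sigma(0)e|\le\tfrac54|Se|.
\]
If $|\xi|<\rho/10$, then $\|d\sigma(\xi)-d\sigma(0)\|\le2|\xi|/\rho\le1/5$
by the Schwarz lemma. Hence
\[
|\pi^\perp d\sigma(\xi)e|<\tfrac34|Se|\le|\pi\,d\sigma(\xi)e|,
\]
which means that $\sigma(\xi)\in Y_{L'}$. Moreover, the differential of
$\xi\mapsto S^{-1}\pi(\sigma(\xi)-y)$ differs from the identity by at most
$1/4$ on the ball $\{|\xi|<\rho/10\}$. So this mapping is injective there
and its image contains the ball of radius $3\rho/40$ about the origin.
Applying $S$ we see that $y$ is the center of a sheet over $L'$ of radius
$3\rho/50$. Thus $\delta_{L'}(y)\ge\delta_L(y)/20$, and \eqref{e:compare}
follows by symmetry.

Now we cover $\Gr$ by finitely many sets $V_j=\U(L_j,1/4)$ and apply Lemma
\ref{L:patch} to $P=\gamma$, $U_j=\U(L_j,1/2)$ and $u_j=u_{L_j}$. The
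resulting function $v_0$ satisfies $e^{-v_0}\le\delta_{L_j}$ on
$\gamma^{-1}(U_j)$.
\end{proof}

The function $v_0$ need not be an exhaustion, because infinitely many large
sheets may accumulate at $\partial Y$. This is handled by a variant of
Oka's argument for domains with infinitely many sheets \cite{O}.

\begin{Lemma}\label{L:sheets}
Let $Y\subset\C^N$ be a submanifold with a continuous plurisubharmonic
function $v$ such that every $y\in Y$ is the center of a sheet of radius
$e^{-v(y)}$. Then $Y$ is Stein.
\end{Lemma}

\begin{proof}
By (D) it suffices to show that every component $Z$ of a set $\{v<t\}$ is
Stein. Let $\kappa=e^{-t}/3$ and let $d_Y$ be the inner distance on $Y$,
that is, the infimum of the lengths of paths. Every $y\in Z$ is the center
of a sheet of radius $3\kappa$. A path of length less than $2\kappa$
starting at $y$ cannot leave the compact part of this sheet where
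$|\xi|\le2\kappa$. So the $d_Y$-ball of radius $2\kappa$ about $y$ is
relatively compact in $Y$. Lifting segments to the sheet we also get
$d_Y(a,y)\le2|a-y|$ for all $a$ in this ball.

Fix a point in $Z$. For $y\in Z$ let $n(y)$ be the least number of steps in
a chain of points of $Z$ joining the fixed point to $y$, with consecutive
points at $d_Y$-distance less than $\kappa$. It is finite since $Z$ is
connected. The sets $\{n\le m\}$ are relatively compact in $Y$ by induction
on $m$. Indeed, if $\{n\le m\}$ is relatively compact, then it is covered
by finitely many $d_Y$-balls of radius $\kappa$ centered in $Z$, and the
doubled balls cover $\{n\le m+1\}$.

For $a\in Z$ consider the real affine function
\[
\ell_a(y)=n(a)+16\kappa^{-2}(|y|^2-|y-a|^2),
\]
and for $y\in Z$ set
\[
\tau(y)=\sup\{\ell_a(y):\,a\in Z,\ d_Y(a,y)<\kappa\}\ge\ell_y(y)\ge n(y).
\]
If $\kappa/2\le d_Y(a,y)<\kappa$, then $n(a)\le n(y)+1$ and
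$|y-a|\ge\kappa/4$, so $\ell_a(y)\le\ell_y(y)$. Therefore, when $y_0\in Z$
and $d_Y(y,y_0)<\kappa/4$, the supremum can be taken over the fixed set
$\{a\in Z:\,d_Y(a,y_0)<3\kappa/4\}$. The coefficients of these $\ell_a$ are
bounded. Hence $\tau$ is locally the restriction of a finite convex
function on $\C^N$, so it is continuous and plurisubharmonic.

The function $\tau+|y|^2+(t-v)^{-1}$ is strictly plurisubharmonic on $Z$.
Where it does not exceed $m$ we have $n\le m$ and $v\le t-1/m$, so it is an
exhaustion function. By (C) the manifold $Z$ is Stein.
\end{proof}

\begin{Theorem}\label{T:gauss}
Let $Y\subset\C^N$ be a locally Stein submanifold. Suppose that for every
$p\in\partial Y$ there is a smooth strictly plurisubharmonic function on a
neighborhood of $G_p(Y)$ in $\Gr$. Then $Y$ is Stein.
\end{Theorem}

\begin{proof}
The assumption on $G_p(Y)$ holds trivially when $p\in Y$, so it is
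inherited by the intersections of $Y$ with balls. By (D), applied to the
function $|y|^2$, we may assume that $Y$ is bounded. Let $v_0$ and $C$ be
given by Lemma \ref{L:radius}.

For $p\in\overline Y$ there are a neighborhood $W$ of $G_p(Y)$ and a
bounded smooth function $s\ge0$ on $W$ with $dd^cs\ge\omega$. Since $\Gr$
is compact, $\gamma(Y\cap U)\subset W$ for a small ball $U$ about $p$. Thus
there are finitely many balls $V_j\Subset U_j$ with
$\overline Y\subset\bigcup V_j$, and bounded smooth functions $\psi_j\ge0$
on $Y\cap U_j$ with $dd^c\psi_j\ge\gamma^*\omega$.

The functions $v_0+C\psi_j$ are continuous and plurisubharmonic, and their
differences are bounded. We apply Lemma \ref{L:patch} once more, now to the
inclusion of $Y$ into $\C^N$. It gives a continuous function $v_1\ge v_0$
and $C'>0$ such that $v=v_1+C'|y|^2$ is plurisubharmonic. Since $v\ge v_0$,
Lemma \ref{L:sheets} shows that $Y$ is Stein.
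\end{proof}

In the next statement we view $\Gr$ as a projective manifold through the
Pl\"ucker embedding.

\begin{Corollary}\label{C:gauss}
A locally Stein submanifold $Y\subset\C^N$ is Stein if each set $G_p(Y)$,
$p\in\partial Y$, misses some projective hypersurface. In particular, this
is so if each $G_p(Y)$ is finite or is a proper subset of a projective
line.
\end{Corollary}

\begin{proof}
The complement of a projective hypersurface in $\Gr$ is Stein. A finite set
misses a generic hyperplane. A proper subset of a line misses a hyperplane
which meets the line only at an omitted point.
\end{proof}

\section{A surface in $\C^3$}

The surface will be the graph of a holomorphic function over a pseudoconvex
domain, completed by a sequence of disks. We follow Forn\ae ss
\cite{F1,F2} in using a series of logarithms to cut out thin tubes around a
sequence of curves, and in closing each tube by its own chart. To obtain an
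embedding we let the curves be tangent to higher and higher order.
Functions on $\C^*\times\C$ which extend along such a sequence of curves
occur in connection with Levi's extension theorem (see \cite{I}). We need
one which extends along whole tubes and separates their ends.

The coordinates in $\C^3$ are $(z,w,\zeta)$, and $r=1/100$.

\begin{Theorem}\label{T:surface}
There is a bounded connected two-dimensional complex submanifold
$Y\subset\C^3$ with the following properties:
\begin{enumerate}
\item the sets $Y\cap\{z\ne0\}$ and $Y\cap\{|z|<r\}$ are Stein;
\item $0\notin Y$, but there are closed analytic disks in $Y$ whose
boundaries lie in a compact set $K\subset Y$ and whose centers converge to
$0$;
\item $G_p(Y)$ is a point for every $p\in\overline Y\setminus\{0\}$, and
$G_0(Y)$ is the projective line of all planes containing the $z$-axis;
\item $Y$ is the union of an increasing sequence of Stein domains.
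\end{enumerate}
In particular, $Y$ is locally Stein but is not holomorphically convex.
\end{Theorem}

\begin{proof}
For $k\ge1$ we set $m_k=2\cdot8^k$ and
\[
\theta_k(z,\eta)=\bigl(z,\,z^k+(10z)^{m_k}\eta\bigr).
\]
Let $Q=\{(z,\eta):\,|z|<r,\ |\eta|<1\}$ and $Q^*=Q\setminus\{z=0\}$.

\smallskip
{\it Step 1. The domain.} On $D=\{0<|z|<1/2,\ |w|<1/2\}$ consider the
functions
\[
u_n(z,w)=\sum_{k=1}^n8^{-k}\log|w-z^k|,\qquad1\le n\le\infty.
\]
All terms are negative, so the plurisubharmonic functions $u_n$ decrease to
$u_\infty$. The open sets
\[
T_k=\{0<|z|<1/8,\ |w-z^k|<|z|^k/2\}\subset D
\]
are pairwise disjoint, because $|z|^k/2<|w|<3|z|^k/2$ on $T_k$.

Suppose that $(z,w)\in D$, $|z|<1/8$, and $(z,w)\notin T_k$ for all
$k\le n$. Then $|w-z^k|\ge|z|^{k+1}$ for these $k$. Since
$\sum_{k\ge1}(k+1)8^{-k}=15/49<1/3$, we get
\begin{equation}\label{e:outside}
u_n(z,w)>\tfrac13\log|z|>\log|4z|.
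\end{equation}
On the other hand, let $(z,w)=\theta_k(z,\eta)$, where $0<|z|\le r$ and
$|\eta|\le1$. Then $|w-z^k|\le(100|z|^2)^{8^k}\le|z|^{8^k}$. Hence
\begin{equation}\label{e:inside}
(z,w)\in T_k\quad\text{and}\quad u_n(z,w)\le\log|z|<\log|4z|
\quad\text{for }n\ge k.
\end{equation}

The function $u_\infty-\log|4z|$ is plurisubharmonic on $D$, so the open
set $D'=\{u_\infty<\log|4z|\}$ is pseudoconvex. By \eqref{e:outside} it is
covered by the sets $T_k$ and $\{|z|>1/9\}$. We define a function $\lambda$
on $D'$ by
\[
\lambda=\max\{\log|w-z^k|-m_k\log|10z|,\,-1\}\quad\text{on }D'\cap T_k
\]
and by $\lambda=-1$ where $|z|>1/9$. The definitions agree, since
$|w-z^k|<1/16$ and $|10z|>1$ on the overlaps. Thus $\lambda$ is
plurisubharmonic and the open sets
\[
\Omega_n=\{(z,w)\in D':\,\lambda<0,\ u_n<\log|4z|\},\qquad1\le n\le\infty,
\]
are pseudoconvex. The sets $\Omega_n$ with finite $n$ increase to
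$\Omega_\infty$. Since $\lambda\circ\theta_k=\max\{\log|\eta|,-1\}$ on
$\theta_k^{-1}(D'\cap T_k)$, it follows from \eqref{e:outside} and
\eqref{e:inside} that
\begin{equation}\label{e:tubes}
\Omega_n\cap\{|z|<r\}=\bigcup_{k\le n}\theta_k(Q^*),\qquad1\le n\le\infty.
\end{equation}

Note also that $\Omega_\infty$ contains the punctured disks
$\{w=z^k,\ 0<|z|<1/2\}$, where $u_\infty=-\infty$ and $\lambda=-1$. Since
$u_n<0$, every $\Omega_n$ contains the connected compact set
$K'=\{|z|=1/3,\ |w|\le1/3\}$.

\smallskip
{\it Step 2. The function.} Let $\mathcal A$ be the ring of those
$f\in\C[z,z^{-1},w]$ for which $f\circ\theta_j$ is a polynomial in
$(z,\eta)$ for every $j\ge1$. For $f\in\mathcal A$ we set
$f^{[j]}(\eta)=(f\circ\theta_j)(0,\eta)$. We define inductively
\[
R_k=1-\sum_{i<k}P_i,\qquad P_k=R_k^k\,\frac w{z^k},
\]
and claim that $P_k\in\mathcal A$, $P_k^{[k]}=1$ and $P_k^{[j]}=0$ for
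$j\ne k$.

Assume this for the indices less than $k$. Then $R_k\in\mathcal A$,
$R_k^{[j]}=0$ for $j<k$, and $R_k^{[j]}=1$ for $j\ge k$. We have $m_j>j$
and
\[
\frac w{z^k}\circ\theta_j=z^{j-k}\bigl(1+10^{m_j}z^{m_j-j}\eta\bigr).
\]
This proves the claim for $j\ge k$. If $j<k$, then $R_k\circ\theta_j$ is
divisible by $z$. So $P_k\circ\theta_j$ is a polynomial divisible by $z^j$,
and the claim holds again.

Now let
\[
f_k=P_k+\frac14P_k^{m_k+1}\frac{w-z^k}{(10z)^{m_k}}.
\]
If $j\ne k$, then $P_k\circ\theta_j$ is divisible by $z$, and so
$f_k\circ\theta_j$ is a polynomial divisible by $z$. The composition of the
last fraction with $\theta_k$ equals $\eta$. Hence $f_k\in\mathcal A$,
$f_k^{[k]}=1+\eta/4$, and $f_k^{[j]}=0$ for $j\ne k$. Besides,
$f_k(z,0)=0$.

We choose numbers $c_k>0$ such that $c_{k+1}\le c_k/2$ and
$c_k|f_k|\le2^{-k}$ on $\{1/k\le|z|\le k,\ |w|\le k\}$. Then
\[
g=\sum_{k=1}^\infty c_kf_k
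\]
is holomorphic on $\C^*\times\C$ and $g(z,0)=0$. For fixed $j$ the series
of polynomials $\sum_kc_kf_k\circ\theta_j$ converges uniformly on each set
$\{|z|=R,\ |\eta|\le R\}$, $R>0$. By the maximum principle it converges
locally uniformly on $\C^2$ to an entire function $g_j$, and
\begin{equation}\label{e:gj}
g_j=g\circ\theta_j\quad\text{for }z\ne0,\qquad g_j(0,\eta)=c_j(1+\eta/4).
\end{equation}

\smallskip
{\it Step 3. The surface.} The mappings $F_j=(\theta_j,g_j):\C^2\to\C^3$
are injective immersions. Indeed, the first component is $z$. When $z\ne0$
the second component is a nonconstant affine function of $\eta$, and when
$z=0$ the third one is.

The compact sets $F_j(\overline Q)$ are pairwise disjoint and do not
contain the origin. For $z\ne0$ this follows from \eqref{e:inside}. For
$z=0$ it follows from \eqref{e:gj}, because the disks
$\{|\zeta-c_j|\le c_j/4\}$ are disjoint and miss $0$. Moreover,
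\begin{equation}\label{e:limit}
F_j(z,\eta)\to(z,0,0)\quad\text{uniformly on }\overline Q
\text{ as }j\to\infty.
\end{equation}
Indeed, the second component is bounded on $\overline Q$ by
$r^j+10^{-m_j}$. Since $g(z,0)=0$, this gives $g_j\to0$ uniformly on
$\{|z|=r,\ |\eta|\le1\}$, and then on $\overline Q$ by the maximum
principle in $z$. Consequently,
\begin{itemize}
\item[$(*)$] every point $p\ne0$ of the plane $\{z=0\}$ has a neighborhood
which meets at most one of the sets $F_j(\overline Q)$.
\end{itemize}

For $1\le n\le\infty$ let $\Gamma_n$ be the graph of $g$ over $\Omega_n$
and let
\[
X_n=\Gamma_n\cup\bigcup_{j\le n}F_j(Q).
\]
By \eqref{e:tubes} and \eqref{e:gj},
\begin{equation}\label{e:pieces}
X_n\cap\{z\ne0\}=\Gamma_n,\qquad X_n\cap\{|z|<r\}=\bigcup_{j\le n}F_j(Q).
\end{equation}
Each $F_j(Q)$ is a submanifold, because $F_j$ is an injective immersion and
$\overline Q$ is compact. Near any of its points $X_n$ coincides either
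with $\Gamma_n$ or, by $(*)$, with one $F_j(Q)$. So $X_n$ is a locally
closed smooth surface, in which $\Gamma_n$ and the sets $F_j(Q)$, $j\le n$,
are open. It is bounded by \eqref{e:limit} and because $g$ is bounded on
$\{r\le|z|\le1/2,\ |w|\le1/2\}$.

The first set in \eqref{e:pieces} is biholomorphic to $\Omega_n$ and the
second one to a disjoint union of bidisks. Thus both are Stein. Let $K$ be
the graph of $g$ over $K'$ and let $Y$ be the component of $X_\infty$
containing $K$. An open and closed subset of a Stein manifold is Stein, so
$Y$ has property (1).

\smallskip
{\it Step 4. The remaining properties.} The disks $z\mapsto F_j(z,0)$,
$|z|\le1/3$, lie in $X_\infty$ and their boundaries lie in $K$. So they lie
in $Y$. Their centers $(0,0,c_j)$ converge to $0\notin X_\infty$, which
proves (2). By the maximum principle these centers belong to the
holomorphically convex hull of $K$ in $Y$. Hence this hull is not compact.

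Let $p\in\overline{X_\infty}$. If the first coordinate of $p$ is not zero,
then near $p$ the surface lies in the graph of $g$ over $\C^*\times\C$,
which is a closed submanifold of $\{z\ne0\}$. So $G_p(X_\infty)$ is a
point. If $p\ne0$ lies in $\{z=0\}$, then by $(*)$ the surface lies near
$p$ in one set $F_j(\overline Q)$. Since $F_j$ is an immersion and a
homeomorphism on $\overline Q$, the set $G_p(X_\infty)$ is again a point.

A sequence in $X_\infty$ converging to $0$ eventually has the form
$F_{j_i}(z_i,\eta_i)$ with $(z_i,\eta_i)\in Q$, $z_i\to0$ and
$j_i\to\infty$. By \eqref{e:limit} and the Cauchy estimates, the tangent
vectors $\partial_zF_{j_i}(z_i,\eta_i)$ converge to $(1,0,0)$. Thus
$G_0(Y)$ lies in the line of planes containing the $z$-axis. If it were a
proper subset of this line, then $Y$ would be Stein by Corollary
\ref{C:gauss}. This proves (3).

Finally, let $n<\infty$. By \eqref{e:pieces} the surface $X_n$ is locally
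Stein and its closure does not contain $0$. So all sets $G_p(X_n)$ are
points, and $X_n$ is Stein by Corollary \ref{C:gauss}. The open sets $X_n$
increase to $X_\infty$. Therefore, their components containing $K$ increase
to $Y$, and (4) is proved.
\end{proof}

\section{Applications}

We can now answer the first two questions of the introduction.

\begin{Theorem}\label{T:all}
For $1\le d\le N$ the following statements about $d$-dimensional complex
submanifolds of $\C^N$ are equivalent:
\begin{enumerate}
\item every locally Stein submanifold is Stein;
\item every submanifold which is an increasing union of Stein open subsets
is Stein;
\item every bounded connected locally Stein submanifold which is an
increasing union of Stein open subsets is Stein;
\item $d=1$ or $d=N$.
\end{enumerate}
\end{Theorem}

\begin{proof}
A curve in $\C^N$ has no compact components and so is Stein. For open
subsets of $\C^N$ statement (1) is Oka's theorem, and (2) is the theorem of
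Behnke and Stein on increasing unions. Thus (4) implies (1) and (2), and
each of these implies (3).

Let $2\le d<N$, let $Y$ be the surface from Theorem \ref{T:surface}, and
let $\Delta$ be the unit disk. We set
\[
Y'=Y\times\Delta^{d-2}\times\{0\}\subset
\C^3\times\C^{d-2}\times\C^{N-d-1}.
\]
This submanifold is bounded and connected and is an increasing union of
Stein domains. Its intersections with $\{z\ne0\}$ and $\{|z|<r\}$ are
products of Stein manifolds, so it is locally Stein. It is not Stein
because it contains a copy of $Y$ as a closed submanifold. Hence (3) fails.
\end{proof}

Vigna Suria asked whether a holomorphically separable increasing union of
Stein manifolds is Stein. Kusakabe and Ohsawa \cite{KO} gave a
counterexample of dimension three, the punctured anticanonical bundle of
the surface of Forn\ae ss. Theorem \ref{T:surface} gives one in the least
possible dimension, and on it even the weak Nullstellensatz fails.

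\begin{Corollary}
There is an increasing union $Y$ of Stein surfaces with three bounded
holomorphic functions which separate points, give local coordinates, have
no common zeros, and yet generate a proper ideal in $\mathcal O(Y)$.
\end{Corollary}

\begin{proof}
We take the functions $z$, $w$, $\zeta$ on the surface from Theorem
\ref{T:surface}. Suppose that $zh_1+wh_2+\zeta h_3=1$ with
$h_i\in\mathcal O(Y)$. At the centers of the disks in property (2) the
functions $|h_i|$ do not exceed their maxima on $K$, while $z$, $w$ and
$\zeta$ tend to zero. This is a contradiction.
\end{proof}

\end{document}
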